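\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\wH}{\widehat H}
\newcommand{\wG}{\widehat G}
\newcommand{\tth}{\widetilde\theta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
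\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title[The density of collapsed gaps]{Acceleration and the Density of Collapsed Gaps: The Dry Ten Martini Problem for Typical Analytic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the missing gaps of a typical analytic one-frequency Schr\"odinger operator. For every irrational frequency and a prevalent potential, the collapsed gap labels have a natural density, the same in every arithmetic progression. It equals the density of states of the energies with acceleration at least two, and it is positive as soon as one such energy exists. Thus a typical operator has all gaps open if its acceleration never exceeds one, and loses a positive proportion of its gaps otherwise.

For the potential $\lambda f$, this proportion tends at large coupling to the measure of the set on which $f$ is more than two-to-one. This settles Goldstein's question for prevalent $f$. We also prove that the acceleration of a typical potential skips no integer, and that each of its positive values is taken on a set of positive measure.

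The proof reduces a neighborhood of any supercritical energy to a versal family of polynomials. Where the roots are simple, a KAM scheme valid at every irrational frequency turns them into exact phases of the dual slow cocycle.
\end{abstract}

\maketitle

\section{Introduction}

How many of the gaps allowed by topology does a quasiperiodic operator really have? The almost Mathieu operator has all of them. Li, Wang, Wang and Zhou \cite{LWWZ} recently found that other analytic potentials can miss infinitely many, and that such potentials are too numerous to be neglected. Their examples lie near one explicit model, and the frequency is Diophantine. Here we count the missing gaps of a typical analytic potential at an arbitrary irrational frequency. The count is governed by Avila's acceleration.

\subsection{Gap labels and collapsed gaps}

Throughout, $\alpha$ is irrational, $r>0$, and $\cV=C^\omega_r(\T,\R)$. For $v\in\cV$ consider
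$$
(H_{v,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad n\in\Z,
$$
with integrated density of states $\cN_v$. On a bounded gap, $\cN_v$ equals the fractional part $\{\ell\alpha\}$ for some $\ell\in\Z\setminus\{0\}$ \cite{JM82}. The label $\ell$ is \emph{collapsed} if $\cN_v$ takes this value at a single energy, and \emph{open} otherwise. We denote the set of collapsed labels by $\mathcal C(v)$.

Let $L_v(E;y)$ be the Lyapunov exponent at the phases $x+iy$. The acceleration
$$
\omega_v(E)=\frac1{2\pi}\partial_y^+L_v(E;0)
$$
is a nonnegative integer \cite{Avila15}. A spectral energy is supercritical if $L_v(E;0)>0$, subcritical if $L_v(E;0)=\omega_v(E)=0$, and critical otherwise.

The Dry Ten Martini Problem asks whether $\mathcal C(v)$ is empty. Avila--You--Zhou \cite{AYZ} proved this for the noncritical almost Mathieu operator. Li--Xu--Zhou \cite{LXZ} opened the supercritical gaps of acceleration one, the Type~I case of \cite{GJY}. At higher acceleration the supercritical spectrum is still nowhere dense \cite{GJY+,HSY}, but single labels may collapse. A counterexample at acceleration two, due to Ge--Xu--Wang--Zhao, is reported in \cite{GJY+}. The strongest result so far is \cite[Theorem~1.2]{LWWZ}: for Diophantine $\alpha$, $N\ge2$ and $\lambda>1$, the potentials with infinitely many collapsed labels form a non-shy set in every neighborhood of $2\lambda\cos(2\pi Nx)$. This leads to the following question.

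\begin{problem}
For a typical analytic potential, when are all gaps open? If they are not, what proportion of the labels is collapsed?
\end{problem}

Typical will mean prevalent. A subset of $\cV$ is \emph{prevalent} if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure \cite{HSY92}. Countable intersections of prevalent sets are prevalent. Put
$$
\mathfrak d(v)=d\cN_v\big(\{E:\omega_v(E)\ge2\}\big).
$$

\begin{theorem}\label{thm:density}
Fix an irrational $\alpha$ and $r>0$. For prevalent $v\in\cV$ and all integers $a$ and $b\ne0$,
\begin{equation}\label{eq:density}
\lim_{M\to\infty}\frac1M\#\{0\le j<M:\ a+bj\in\mathcal C(v)\}=\mathfrak d(v).
\end{equation}
Moreover, exactly one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\omega_v\le1$ on $\R$, and all labels are open.
\item $\omega_v(E)\ge2$ for some $E$, and $\mathfrak d(v)>0$.
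\end{enumerate}
\end{theorem}

In particular, a typical operator with one collapsed label has a positive proportion of them, in every residue class. Formula \eqref{eq:density} does not follow from the equidistribution of $\ell\alpha$. The set $\cN_v(\{\omega_v\ge2\})$ is compact but need not have interior, and a compact set of positive measure can miss a whole orbit of the rotation.

\subsection{Goldstein's question}

The following question of M.~Goldstein is recorded in \cite[Problem~2]{LWWZ}.

\begin{problem}\label{prob:G}
Let $f\in\cV$ be generic, with fundamental period one. Is $\mathcal C(\lambda f)$ finite for all sufficiently large $\lambda$?
\end{problem}

It is shown in \cite{LWWZ} that, for Diophantine $\alpha$, the functions $f$ with this property are not prevalent. The next theorem says for which $f$ the property fails, and by how much.

\begin{theorem}\label{thm:goldstein}
Fix an irrational $\alpha$ and $r>0$. For every $f\in\cV$ of fundamental period one,
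\begin{equation}\label{eq:limit}
\lim_{\lambda\to\infty}\mathfrak d(\lambda f)=\Leb\{x\in\T:\ \#f^{-1}(f(x))>2\}.
\end{equation}
For prevalent $f$, formula \eqref{eq:density} holds with $v=\lambda f$ for almost every sufficiently large $\lambda$. If $f$ is a Morse function with two critical points, then $\mathcal C(\lambda f)=\varnothing$ for all large $\lambda$.
\end{theorem}

The limit in \eqref{eq:limit} is positive exactly when $f$ has at least two local maxima. Morse functions are prevalent. So for prevalent $f$, Problem~\ref{prob:G} has a positive answer if and only if $f$ has a single local maximum. The last assertion of the theorem is a direct consequence of \cite{LXZ}.

\subsection{Acceleration strata}

Avila \cite{Avila15} asked whether typical perturbations of $2\lambda\cos(2\pi Nx)$ display each acceleration $1,\dots,N$ on a set of positive measure. This question is treated in \cite{LWX,LWWZ}. On the way to Theorem~\ref{thm:density} we obtain a global counterpart, in which no model potential appears.

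\begin{theorem}\label{thm:strata}
Fix an irrational $\alpha$ and $r>0$. For prevalent $v\in\cV$ and every open interval $I$, the values of $\omega_v$ on $I$ are consecutive integers. Each positive value is taken on a subset of $I$ that has positive Lebesgue measure and positive $d\cN_v$-measure.
\end{theorem}

\subsection{Main ingredients}

The mechanism of collapse comes from \cite{LWWZ}. At acceleration $k$ the Aubry dual has $2k$ neutral modes \cite{GJYZ}. A label fixes one signed sum of their phases, and for $k\ge2$ this leaves room to avoid every resonance between two phases. In \cite{LWWZ} the phases and their variation are supplied by the almost Mathieu operator. We have to produce them near an arbitrary supercritical energy.

\subsubsection{A versal model}
At suitable scales, the solutions that decay in both directions are described by the roots of finitely many polynomials of total degree $2k$. We prove that the map from the potential to their coefficients is a submersion, with bounds that survive at multiple roots (Proposition~\ref{prop:model}). The reason is that a second-order equation has at most one decaying solution, a fact that also underlies the level separation in \cite{FSW}. The scales are found by pigeonholing the singular regions. A related argument appears for Diophantine frequencies in \cite{HSY}, and the link between acceleration and zeros of determinants is due to Han--Schlag \cite{HS}.

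\subsubsection{Exact phases at every frequency}
Simple real roots give an almost diagonal frame of the dual slow cocycle. This cocycle was introduced in \cite{GJ,CCB,LWWZ}; we give a short construction with the bounds that we need. We then diagonalize it without solving the diagonal cohomological equations. This idea is taken from \cite{AFK,HY}, and it removes all conditions on $\alpha$. At nonresonant parameters we obtain the exact values of the acceleration and of $\cN_v$ (Proposition~\ref{prop:chart}).

\subsubsection{Counting the labels}
Versality shows that a typical energy line meets only simple collisions of roots. It also makes the resonances transverse to each level set of $\cN_v$. A maximal inequality for rotations then shows that few labels fall into resonances of high order (Proposition~\ref{prop:cell}).

\section{Preliminaries}

\subsection{Notations}
The elements of $\cV$ are the one-periodic bounded holomorphic functions on $|\Im x|<r$ that are real on $\R$. We call them \emph{real}, and write $\BB(V,\delta)$ for a ball in the complexification of $\cV$. The supremum norm on a strip of half-width $h$ is $\|\cdot\|_h$. We set $e(x)=e^{2\pi ix}$ and $\|x\|_\T=\dist(x,\Z)$ for $x\in\C$, and $\langle F\rangle=\int_\T F$. The letters $c,C$ denote positive constants.

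We usually absorb the energy into the potential. For $V=v-E$ we write $L(V;y)$, $L(V)=L(V;0)$, $\omega(V)$ and $N(V)=\cN_v(E)$. The $m$-step transfer matrix is $A_m(x)$. For $\Lambda\subset\Z$, the restriction of $H_{V,x}$ to $\Lambda$ has determinant $f_\Lambda$ and inverse $G_\Lambda$, and $G_V(x)=H_{V,x}^{-1}$. For matrices and vectors put
$$
\|G\|_{[\mu]}=\sup_m\sum_{m'}|G(m,m')|e^{\mu|m-m'|},\qquad
\|\psi\|_{[\mu]}=\sum_m|\psi(m)|e^{\mu|m|}.
$$
Since $\cN_v$ is continuous and monotone, $d\cN_v(K)=\Leb\cN_v(K)$ for Borel sets $K$.

\subsection{Lyapunov exponents and Green's functions}
The exponent $L(V)$ is continuous in $V$ \cite{BJ}. The function $y\mapsto L(V;y)$ is convex and piecewise affine with slopes in $2\pi\Z$, and it is even for real $V$. The acceleration is upper semicontinuous and vanishes off the spectrum \cite{Avila15}.

Call $y$ a \emph{hyperbolic height} of $V$ if $\|G_V(x)\|_{[\mu]}$ is bounded on the line $\Im x=y$ for some $\mu>0$. This is an open condition on $(V,y)$, equivalent to uniform hyperbolicity of the cocycle on that line. If $L(V;\cdot)$ is positive and affine near $y$, then $y$ is hyperbolic \cite[Theorem~6]{Avila15}. At a hyperbolic height, the derivative of $L(V;y)$ in the direction $W$ is the real part of
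$$
\cT_y(W)=\int_{\Im x=y}W(x)\,G_V(x)(0,0)\,dx .
$$
Taking $W=V'$ and $W=iV'$ gives
\begin{equation}\label{eq:slope}
\omega(V;y):=\frac1{2\pi}\partial_yL(V;y)=-\frac1{2\pi i}\cT_y(V')\in\Z .
\end{equation}
We use the resolvent identity in the following standard form.

\begin{lemma}\label{lem:pave}
Let $\Lambda\subset\Z$ be an interval, possibly infinite. Suppose that each $m\in\Lambda$ lies in a finite interval $\Lambda(m)\subset\Lambda$ with
$\sum_{m'}|G_{\Lambda(m)}(m,m')|e^{\mu|m-m'|}\le B$.
Suppose that the endpoints of $\Lambda(m)$ that are not endpoints of $\Lambda$ contribute at most $e^{-\mu}/2$ to this sum. Then $\|G_\Lambda\|_{[\mu]}\le2B$.
\end{lemma}

\begin{proof}
The matrix $R$ with rows $G_{\Lambda(m)}(m,\cdot)$ satisfies $\|RH_\Lambda-I\|_{[\mu]}\le1/2$. A Neumann series gives a left inverse of $H_\Lambda$, and its transpose is a right inverse.
\end{proof}

\subsection{Results quoted from the global theory}
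Let $q_n$ be the continued fraction denominators of $\alpha$. Put $\beta(\alpha)=\limsup q_n^{-1}\log q_{n+1}$ and $\mathfrak L=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(\cite[Main Theorem]{Avila15})} The set $\mathcal A\subset\cV$ of potentials without critical energies is open and prevalent.
\item \textup{(\cite{LXZ}, in the form stated in \cite[\S1.3]{LWWZ})} If $E$ is supercritical, $\omega_v(E)=1$ and $\cN_v(E)=\{\ell\alpha\}$ with $\ell\ne0$, then $\ell$ is open.
\item \textup{(\cite[Theorems~3.2, 3.3]{AYZ}; see also \cite[\S2.1]{Ge})} Let $E$ be subcritical and $\cN_v(E)=\{\ell\alpha\}$. Consider conjugacies
\begin{equation}\label{eq:AR}
B(x+\alpha)^{-1}A_1(x)B(x)=\pm\big(I+d\mathfrak L+F(x)\big),\qquad d\in\R,
\end{equation}
where $B:\T\to\mathrm{PSL}(2,\R)$ is analytic and $\alpha\deg B$ is twice the rotation number modulo one. If $\beta(\alpha)=0$, there is one with $F=0$. If $\beta(\alpha)>0$, there are $h,c>0$ and infinitely many $n$ with $q_{n+1}\ge e^{cq_n}$ for which there is one with
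$$
|d|\le1,\qquad\log\|B\|_h\le q_{n+1}e^{-cq_n},\qquad\log\|F\|_h\le-c2^{-n}q_{n+1}.
$$
\end{enumerate}
\end{theorem}

Parts (b) and (c) serve only to show that labels of acceleration at most one are open. Our lower bounds on the density of collapsed labels, and Theorem~\ref{thm:strata}, do not use them.

\subsection{Two lemmas on rotations}

\begin{lemma}\label{lem:sum}
Let $q\to\infty$ along the denominators of $\alpha$. Uniformly for $M<q/2$ and $|\Im z|,|\Im\zeta|\le r$,
$$
\sum_{|j|\le M,\ j\ne j_0}\log|e(z+j\alpha)-e(\zeta)|=(2M+1)\int_\T\log|e(z+t)-e(\zeta)|\,dt+o(q),
$$
where $j_0$ is the index of the smallest term.
\end{lemma}

\begin{proof}
Replace $\log|\cdot|$ by $\log\max(|\cdot|,\delta)$. For fixed $\delta$ the formula then follows from equicontinuity and unique ergodicity. The replacement changes the integral by $O(\delta)$. The points $j\alpha$, $|j|\le M$, are $1/(2q)$-separated, so it changes the sum over $j\ne j_0$ by $O(\delta q)$.
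\end{proof}

\begin{lemma}\label{lem:max}
Let $\beta$ be irrational, $\vartheta_0\in\T$ and $0<w\le1/4$. Let $U\subset\T$ be a random compact set with $\PP\{\dist(\vartheta,U)\le2w\}\le Kw$ for every $\vartheta\in\T$. Put
$\mathsf A_M(U)=M^{-1}\#\{0\le j<M:\vartheta_0+j\beta\in U\}$. Then
$$
\mathbb E\sup_{M\ge1}\mathsf A_M(U)\le CKw\log(1/w).
$$
\end{lemma}

\begin{proof}
Let $U'$ be the closed $2w$-neighborhood of $U$. The proportion of any fixed finite set that lies in $U'$ has expectation at most $Kw$. Let $q\le1/w<q'$ be consecutive denominators of $\beta$.

The ranges $M\le1/w$ and $wq'\le M\le q'$ meet $O(\log(1/w))$ dyadic blocks, and $\mathsf A_M\le2\mathsf A_{2^i}$ for $2^{i-1}<M\le2^i$. If $q\le M\le wq'$, then $j\beta$ is within $w$ of $(j\bmod q)\beta$ for $j<M$, so $\mathsf A_M(U)\le2\mathsf A_q(U')$. Finally, any $q'$ consecutive points of the orbit lie within $2/q'<2w$ of distinct points of $q'^{-1}\Z/\Z$. For $M\ge q'$, therefore, $\mathsf A_M(U)$ is at most twice the proportion of this grid that lies in $U'$.
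\end{proof}

\section{A versal model at supercritical energies}

\begin{proposition}\label{prop:model}
Let $V_0\in\cV$ satisfy $L:=L(V_0)>0$ and $\omega(V_0)=k\ge1$, and put $\mu=L/8$. For every $T\ge1$ there are arbitrarily small $\tau>0$, an integer $n$, and monic polynomials $P_i(x,V)$ in $x$, of total degree $2k$, with the following properties. Their coefficients are holomorphic in $V\in\BB(V_0,\tau)$ and real for real $V$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item All roots have modulus at most $2$, and two roots of the same $P_i$ differ by less than $1/2$. If $\theta,\theta'$ are roots of $P_i,P_{i'}$ and $|m|\le4n$, then $\|\theta-\theta'+m\alpha\|_\T\ge\tau$, unless $i=i'$ and $m=0$.
\item Let $\tau^T\le\eta\le1$ and $|y|\le\tau$, and suppose $|y-\Im\theta|\ge\eta$ for all roots $\theta$. Then $\|G_V(x)\|_{[\mu]}\le\tau^{-1}\eta^{-2k}$ for $\Im x=y$. If moreover $V$ is real and $y>0$, then $2\omega(V;y)$ is the number of roots with $|\Im\theta|<y$.
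\item To each root $\theta$ of $P_i$ corresponds a vector $\psi$ supported in $[-2n,2n]$, with $\|\psi\|_{[\mu]}\le\tau^{-1}$ and $\|H_{V,\theta}\psi\|_{[\mu]}\le\tau^T$. It is a holomorphic function of $(\theta,V)$, real for real arguments. For some $\chi$ with $\tau\le|\chi|\le\tau^{-1}$,
$$
\partial_WP_i(\theta)=\chi\sum_mW(\theta+m\alpha)\psi(m)^2,\qquad
\partial_xP_i(\theta)=\chi\sum_mV'(\theta+m\alpha)\psi(m)^2 .
$$
If $V$ is real and $|\Im\theta|\le\tau$, then $|\sum_m\psi(m)^2|\ge1/2$.
\item For real $V$ and $\tau^T\le\eta\le1$, one has $N(V-\eta)-N(V+\eta)\le\tau^{-1}\eta^{1/(2k+1)}$.
\item Let $\Phi(V)\in\C^{2k}$ be the vector of all nonleading coefficients. On $\R^{2k}$, the map $d\Phi(V_0)$ has a right inverse of norm at most $\tau^{-1}$, whose values are real trigonometric polynomials of degree at most $\log(1/\tau)$.
\end{enumerate}
\end{proposition}

The point is that all losses are a fixed power of $\tau$, while the errors are an arbitrarily high power.

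\begin{proof}
We choose a large integer $\Gamma$ depending on $T$, then a small $\varepsilon$, and then let $q\to\infty$ along the denominators of $\alpha$. The constants $c,C$ do not depend on $T$, $\Gamma$, $\varepsilon$ or $q$. Put $n_0=\lfloor\varepsilon q\rfloor$ and $\kappa=L/100$. The transfer matrices below are those of $V_0$. By the uniform subadditive bound \cite{Furman},
\begin{equation}\label{eq:upper}
\log\|A_m(x)\|\le mL+\kappa n_0,\qquad 0\le m\le n_0,\quad|\Im x|\le1/q .
\end{equation}

\step{Step 1. The singular phases.}
Let $u=\log\|A_{n_0}\|$. Call a point $z$ with $|\Im z|\le1/q$ \emph{singular} if $u(z)<(L-\kappa)n_0$. The function $u$ is subharmonic and $0\le u\le Cn_0$. Hence \cite[Lemma~2.2]{GS}, for $|\Im x|\le r/4$,
$$
u(x)=\int\log|e(x)-e(\zeta)|\,d\nu(\zeta)+h(x),
$$
where $\nu\ge0$ has mass at most $Cn_0$, and $h$ is harmonic with $|\nabla h|\le Cn_0$.

Let $z$ be singular and $M=\lfloor cn_0\rfloor\le n_0/2$, with $c$ small. We have $|u(x+\alpha)-u(x)|\le C$, and $u$ is $e^{Cn_0}$-Lipschitz. So $u\le(L-\kappa/2)n_0$ on the circles $|e(x)-e(z+j\alpha)|=e^{-Cn_0}$, $|j|\le M$. On the other hand, $\int_\T u(z+t)\,dt\ge n_0L(V_0;\Im z)\ge n_0L$. Average the representation of $u$ over these circles, sum over $j$, and use Lemma~\ref{lem:sum}. This gives
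$$
-\int\log\max\Big(\min_{|j|\le M}|e(z+j\alpha)-e(\zeta)|,\ e^{-Cn_0}\Big)d\nu(\zeta)\ge cn_0^2 .
$$
The points $\zeta$ at distance at least $q^{-2}/2$ from $\{z+j\alpha\}_{|j|\le M}$ contribute $O(n_0\log q)$. Hence the $q^{-2}/2$-neighborhood of this orbit segment has $\nu$-measure at least $cn_0$. Take a maximal disjoint family of such neighborhoods. We obtain points $z_1,\dots,z_K$, with $K\le C$, such that
\begin{equation}\label{eq:cover}
\text{each singular point is within $q^{-2}$ of some $z_i+j\alpha$ with $|j|\le n_0$.}
\end{equation}

We now merge segments that are close. Start with $\varrho=q^{-2}$ and $n_1=C_1n_0$, where $C_1$ is the constant fixed in Step~2, and repeat the following moves as long as possible.
\begin{itemize}
\item If $\|z_i-z_{i'}-j\alpha\|_\T\le100\varrho$ for some $i\ne i'$ and $|j|\le20\Gamma n_1$, delete $z_{i'}$ and replace $(n_1,\varrho)$ by $(21\Gamma n_1,101\varrho)$.
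\item If $0<|\Im z_i|\le100\varrho$, replace $z_i$ by $\Re z_i$ and $\varrho$ by $101\varrho$.
\end{itemize}
There are at most $2K$ moves, so $\varrho\le Cq^{-2}$ at the end. Put $n=\Gamma n_1$; for small $\varepsilon$ we have $20n<q$. Let $x_i\in[0,1)$ be the real points that remain. Then:
\begin{equation}\label{eq:geometry}
\begin{gathered}
\text{the points $x_i+j\alpha$, $|j|\le10n$, are $100\varrho$-separated;}\\
\text{each singular $x$ with $|\Im x|\le20\varrho$ is within $\varrho$ of one with $|j|\le n_1$.}
\end{gathered}
\end{equation}
Note that $q$ and $\varrho^{-1}$ are $e^{o(n_1)}$. From now on $\|V-V_0\|_r\le e^{-Cn_0}$, so that determinants of size at most $n_0$ differ from those of $V_0$ by at most $1$.

\step{Step 2. Good boxes.}
An interval $\Lambda$ with $n_0-2\le|\Lambda|\le n_0$ is \emph{good} at $x$ if $|f_\Lambda(x)|\ge e^{(L-10\kappa)n_0}$ for the potential $V_0$. By Cramer's rule and \eqref{eq:upper}, the Green's function for $V$ then satisfies
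$$
|G_\Lambda(m,m')|\le e^{-L|m-m'|+13\kappa n_0}.
$$
The entries of $A_{n_0}$ are such determinants, up to sign. So if $x+j\alpha$ is not singular, $[j,j+n_0)$ contains a box that is good at $x$.

We claim that for every real $z$, any $C_1n_0$ consecutive integers contain a box that is good on the whole disc $D(z,10\varrho)$. By \eqref{eq:cover}, at most $3Kn_0$ of these integers $j$ make $z+j\alpha$ singular. By Jensen's formula, an entry of $A_{n_0}$ that exceeds $1$ in modulus somewhere on $\T$ has at most $Cn_0$ zeros in $|\Im x|\le r/2$. The discs $D(z+j\alpha,20\varrho)$ are disjoint. Hence, if $C_1$ is large, there are an index $j$ in the first half of the range and an entry of modulus at least $\frac12e^{(L-\kappa)n_0}$ at $z+j\alpha$, with no zero in $D(z+j\alpha,20\varrho)$. The claim follows from \eqref{eq:upper} and Harnack's inequality.

Say that a longer interval has \emph{good ends} if it begins and ends with a good box. Lemma~\ref{lem:pave} gives
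\begin{equation}\label{eq:regular}
\|G_\Lambda\|_{[2\mu]}\le e^{Cn_0}\quad\text{if $\Lambda$ has good ends and no $x+j\alpha$, $j\in\Lambda$, is singular.}
\end{equation}

\step{Step 3. Local determinants.}
Let $D_i=D(x_i,10\varrho)$. Choose intervals $\Lambda^-=[a',a-1]$ and $\Lambda^+=[b+1,b']$ with good ends on $D_i$, where
$$
-a,\ b\in[n_1,2n_1],\qquad -a',\ b'\in[n,2n],
$$
and put $\Lambda_i=[a',b']$. By \eqref{eq:geometry}, the bound \eqref{eq:regular} applies to $\Lambda^\pm$ on $D_i$. It applies to $\Lambda_i$ on the annulus $\varrho<|x-x_i|<10\varrho$.

Let $\mathsf S$ be the Schur complement of $H_{\Lambda_i}$ on $[a,b]$, and set
$$
f_i=\det\mathsf S=\frac{f_{\Lambda_i}}{f_{\Lambda^-}f_{\Lambda^+}} .
$$
The matrix $\mathsf S$ differs from $H_{[a,b]}$ only in the first and last diagonal entries. Its minors are at most $e^{Cn_1}$, and $(\adj\mathsf S)(a,b)=\pm1$. Thus $G_{\Lambda_i}(a,b)=\pm1/f_i$, and $|f_i|\ge e^{-Cn_0}$ on the annulus. Let $P_i$ be the monic polynomial whose roots are the zeros of $f_i$ in $D_i$. Its degree does not depend on $V$, and its coefficients are holomorphic in $V$ and real for real $V$.

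Let $\Psi$ extend a vector from $[a,b]$ to $\Lambda_i$ by $\psi(m)=-G_{\Lambda^-}(m,a-1)\psi(a)$ on $\Lambda^-$, and likewise on $\Lambda^+$. The Schur formula gives
\begin{equation}\label{eq:schur}
g_i:=f_i\,(G_{\Lambda_i}-G_{\Lambda^-\cup\Lambda^+})=\Psi(\adj\mathsf S)\Psi^{\mathsf T},\qquad
|g_i(m,m')|\le e^{Cn_1-2\mu(|m|+|m'|)} .
\end{equation}
In particular $\|G_{\Lambda_i}\|_{[2\mu]}\le e^{Cn_1}/|f_i|$. Differentiating the determinants, we find
\begin{equation}\label{eq:df}
\partial_Wf_i(x)=\sum_{j\in\Lambda_i}W(x+j\alpha)\,g_i(j,j).
\end{equation}
The same formula with $W=V'$ gives $\partial_xf_i$.

Put $\psi=\pm\Psi(\adj\mathsf S)\delta_b$, with the sign chosen so that $\psi(a)=1$. Then $|\psi(m)|\le e^{Cn_1-2\mu|m|}$. At a zero of $f_i$, the vector $\psi$ is annihilated by $H_{\Lambda_i}$, and $\adj\mathsf S$ is symmetric of rank one. Therefore
\begin{equation}\label{eq:rankone}
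g_i=\pm\psi\psi^{\mathsf T}/\psi(b),\qquad e^{-Cn_1}\le|\psi(b)|\le e^{Cn_1}\qquad\text{at the zeros of $f_i$.}
\end{equation}
The lower bound on $\psi(b)$ comes from the entry $g_i(a,a)$.

\step{Step 4. Counting the roots.}
Cut $\T$ into $O(q^2)$ arcs of length at most $4\varrho$. Among them include the \emph{special} arcs $x_i+j\alpha+[-2\varrho,2\varrho]$, $|j|\le n/2$. To such an arc attach the interval $\Lambda_i-j$. To any other arc attach an interval between $[-n/8,n/8]$ and $[-n/4,n/4]$, with good ends on the disc of radius $10\varrho$ about the midpoint of the arc. By \eqref{eq:geometry}, this interval satisfies \eqref{eq:regular} whenever $\Re x$ lies in the arc and $|\Im x|\le2\varrho$.

Call $y\in[-2\varrho,2\varrho]$ \emph{admissible} if $|f_i|\ge e^{-\mu n/100}$ on $D_i\cap\{\Im x=y\}$ for all $i$. The heights $\pm2\varrho$ are admissible. On an admissible line we apply Lemma~\ref{lem:pave} to $\Z$, using at the site $m$ the translate of the interval attached to $x+m\alpha$. We obtain
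\begin{equation}\label{eq:line}
\|G_V(x)\|_{[\mu]}\le e^{Cn_1}\max_i\sup_{D_i\cap\{\Im x=y\}}|f_i|^{-1}.
\end{equation}

On admissible lines and on the vertical segments through the endpoints of the arcs, all attached Green's functions have norm at most $e^{\mu n/50}$. The origin is at distance at least $n/8$ from the boundary of each attached interval. By the resolvent identity, their $(0,0)$ entries agree up to $O(e^{-cn})$ with $G_V(x)(0,0)$ on the lines, and with each other on common vertical segments.

Let $y<y'$ be admissible, and cut the strip between them into rectangles over the arcs. In \eqref{eq:slope}, replace $G_V$ by the attached Green's functions and add the vertical sides, which cancel in pairs up to $O(e^{-cn})$. By Cauchy's theorem only the special rectangles contribute. With $R_i=[x_i-2\varrho,x_i+2\varrho]\times[y,y']$, we get
$$
\begin{aligned}
2\pi i\big(\omega(V;y')-\omega(V;y)\big)
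&=\sum_i\oint_{\partial R_i}\sum_{|j|\le n/2}V'(x+j\alpha)G_{\Lambda_i}(j,j)\,dx+o(1)\\
&=\sum_i\oint_{\partial R_i}\frac{\partial_xf_i}{f_i}\,dx+o(1).
\end{aligned}
$$
The second line uses \eqref{eq:schur}, \eqref{eq:df} and the holomorphy of $G_{\Lambda^\pm}$. By integrality,
\begin{equation}\label{eq:count}
\omega(V;y')-\omega(V;y)=\#\{\text{roots }\theta:\ y<\Im\theta<y'\}.
\end{equation}
Since $\omega(V_0;\pm2\varrho)=\pm k$ for large $q$, the total degree of the $P_i$ is $2k$. The maximum principle now gives
\begin{equation}\label{eq:unit}
e^{-Cn_1}\le|f_i/P_i|\le e^{Cn_1}\quad\text{on }D_i .
\end{equation}

Set $\tau=e^{-C_*n_1}$ with a large constant $C_*$, and take $\Gamma$ so large that $e^{-\mu n/100}\le\tau^{2kT+1}$. Then (P1) follows from \eqref{eq:geometry}. Property (P2) follows from \eqref{eq:line}--\eqref{eq:unit} and the evenness of $L(V;\cdot)$. The formulas in (P3) follow from \eqref{eq:df}, \eqref{eq:rankone} and \eqref{eq:unit}. The vector $H_{V,\theta}\psi$ has only the two entries $\psi(a')$ and $\psi(b')$, which gives its bound. For real $x$ and $V$ we have $\sum\psi(m)^2\ge1$, so Cauchy's estimate gives the last claim of (P3).

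For (P4), let $\eta'=\eta^{1/(2k+1)}$. Let $x$ be real and at distance at least $\eta'$ from all $\theta+j\alpha$, where $\theta$ is a root and $|j|\le n/2$. This excludes a set of measure $O(n\eta')$. With $\Lambda$ the attached interval, $\varphi=G_\Lambda\delta_0$ satisfies
$$
\|\varphi\|\le e^{Cn_1}\eta'^{-2k},\qquad\|H_{V,x}\varphi-\delta_0\|\le e^{Cn_1}\eta'^{-2k}\eta .
$$
Hence $\|\mathbf 1_{[-\eta,\eta]}(H_{V,x})\delta_0\|\le e^{Cn_1}\eta'$. Integration in $x$ gives (P4).

\step{Step 5. Versality.}
Let $V=V_0$. Let $\mathcal Q_i$ be the algebra of polynomials modulo $P_i$, normed by the supremum on $D_i$ of the representative of degree less than $\deg P_i$. The roots lie within $\varrho$ of $x_i$, so reduction modulo $P_i$ maps $H^\infty(D_i)$ to $\mathcal Q_i$ with norm at most $C$. In $\mathcal Q_i$ we have $\partial_WP_i=(P_i/f_i)\partial_Wf_i$. By \eqref{eq:unit}, it suffices to find a right inverse of $W\mapsto(\partial_Wf_i)_i\in\bigoplus_i\mathcal Q_i$.

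At a root, $\psi$ solves the recursion and $\psi(a)=1$, so $|\psi(0)|+|\psi(1)|\ge e^{-Cn_1}$. By \eqref{eq:rankone}, $|g_i(0,0)|+|g_i(1,1)|\ge e^{-Cn_1}$ there. Hence there is $t\in\{1,\dots,2k+1\}$ such that
$$
g=g_i(0,0)+t\,g_i(1,1)
$$
has modulus at least $e^{-Cn_1}$ at all roots of $P_i$, because each root excludes at most one $t$. Multiplication by $g$ on $\mathcal Q_i$ has norm at most $e^{Cn_1}$ and determinant $\prod_\theta g(\theta)$. So $g$ has an inverse in $\mathcal Q_i$ of norm at most $e^{Cn_1}$.

Let $M=C_2n_1\le10n$. For $j\in\{0,1\}$ put
$$
\Pi_{i,j}(x)=\prod_{\substack{(i',j')\ne(i,j)\\|j'|\le M}}\ \prod_{P_{i'}(\theta)=0}\big(e(x)-e(\theta+j'\alpha)\big).
$$
In the strip $|\Im x|\le1/q$ the integral in Lemma~\ref{lem:sum} is $O(1/q)$. That lemma and \eqref{eq:geometry} give $|\Pi_{i,j}|\le e^{o(q)}$ in this strip, and $|\Pi_{i,j}|\ge e^{-o(q)}$ on $D_i+j\alpha$. Let $p\in\mathcal Q_i$. By Hermite interpolation there is a polynomial in $e(x)$, of degree less than $\deg P_i$, whose product $W_j[p]$ with $\Pi_{i,j}$ satisfies
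$$
W_j[p](\cdot+j\alpha)=p\ \text{ in }\mathcal Q_i,\qquad
|W_j[p]|\le e^{o(q)}\|p\|\ \text{ for }|\Im x|\le1/q .
$$
For every other $(i',j')$ with $|j'|\le M$, the function $W_j[p](\cdot+j'\alpha)$ vanishes in $\mathcal Q_{i'}$.

Take $W=W_0[p/g]+W_1[tp/g]$. By \eqref{eq:df} and \eqref{eq:schur}, the image of $W$ differs from $p$ by at most $e^{Cn_1-4\mu M}\|p\|$, where $C$ does not depend on $C_2$. For large $C_2$, a Neumann series therefore gives a right inverse. Its values are trigonometric polynomials of degree at most $Cn_1$, and its norm is at most $e^{Cn_1}$, also for $\|\cdot\|_r$. Taking real parts proves (P5).
\end{proof}

\section{The slow cocycle at an arbitrary irrational frequency}

In this section we allow a hopping strength $0<\epsilon\le1$, so that $(H_{V,x}u)_n=\epsilon(u_{n+1}+u_{n-1})+V(x+n\alpha)u_n$. The quantities $L,\omega,N$ are those of $V/\epsilon$, and \eqref{eq:slope} is unchanged. The dual phase is denoted by $\phi$.

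\subsection{Diagonalization}
Let $J=\diag(\sigma_1,\dots,\sigma_d)$ with $\sigma_a=\pm1$. For $\Pi\subset\cV$, let $\Pi^\gamma$ be its complex $\gamma$-neighborhood.

\begin{lemma}\label{lem:kam}
Let $\gamma$ be small, depending only on $d$. Let $\theta_a(V)$ and $F(\phi,V)$ be holomorphic for $V\in\Pi^\gamma$ and $|\Im\phi|<\gamma$, with $|\theta_a|\le2$ and $\|F\|\le\gamma^{502}$. For real arguments, assume $\theta_a\in\R$ and $F^*J+JF=0$. Then there are $\tth_a:\Pi\to\R$ such that $\tth_a-\theta_a$ is bounded by $\gamma$ and $\gamma$-Lipschitz, with the following property. If
\begin{equation}\label{eq:NR}
\|\tth_a(V)-\tth_b(V)+m\alpha\|_\T>\gamma(1+|m|)^{-2}\qquad(a\ne b,\ m\in\Z),
\end{equation}
then
$$
\diag(e(\theta_a))\,e^{F(\phi)}=B(\phi+\alpha)\diag\big(e(\xi_a(\phi))\big)B(\phi)^{-1},\qquad\phi\in\T,
$$
where $B$ and $\xi_a$ are continuous, $\|B-I\|\le\gamma$, $\xi_a$ is real, $|\xi_a-\theta_a|\le\gamma$ and $\langle\xi_a\rangle=\tth_a$.
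\end{lemma}

\begin{proof}
Write $|f|_h=\sum_m|\widehat f_m|e^{2\pi h|m|}$, and set
$$
M_s=\gamma^{-(3/2)^s},\qquad h_s=M_s^{-12},\qquad r_s=M_s^{-30},\qquad\varepsilon_s=M_s^{-500}.
$$
At stage $s$ we have a set $\Pi_s\subset\Pi$. On $\Pi_s^{r_s}$ the cocycle has been conjugated holomorphically to $e(\xi^s)e^{F_s}$, where $F_s$ has the symmetry of $F$ and
$$
|F_s|_{h_s}\le\varepsilon_s,\qquad\xi^s=\diag(\theta_a)+\frac1{2\pi i}\sum_{t<s}F_t^{\rm diag}.
$$
We start with $\Pi_0=\Pi$ and $F_0=F$. Put $M=M_s$. Let $\Pi_{s+1}$ consist of those $V\in\Pi_s$ for which the means of $\xi^s$ satisfy \eqref{eq:NR} with $\gamma/2$, for $|m|\le M^{18}$. By Cauchy's estimate, $\|\partial_V\xi^s\|\le M^2$ on $\Pi_s^{r_s/2}$. So the same inequalities hold with $\gamma/4$ on $\Pi_{s+1}^{r_{s+1}}$, where we now work.

Fix $a<b$ and write $\xi^s_b-\xi^s_a=g_0+g$, with $g_0$ constant and $\langle g\rangle=0$. We solve approximately
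\begin{equation}\label{eq:hom}
e(g_0+g)\,Y_{ab}(\cdot+\alpha)-Y_{ab}=(F_s)_{ab}.
\end{equation}
For $K\ge1$, the modes $|m|\ge K$ of $g$ have $h_s$-norm at most
\begin{equation}\label{eq:tail}
C\sum_{t<s}\varepsilon_te^{-\pi h_tK}\le\gamma^2K^{-36}.
\end{equation}
Let $q$ be the largest denominator of $\alpha$ with $q\le M$. We define $g_1$ and $h$ in two cases, and set $K=M/h$.
\begin{itemize}
\item Suppose $\|q\alpha\|_\T\ge M^{-17}$. Let $g_1$ consist of the modes $|m|\le M$ of $g$, and let $h=M^{-17}$. Then $|g-g_1|_{h_s}\le\gamma^2M^{-36}$, while $\|g_0+m\alpha\|_\T\ge\gamma M^{-36}/16$ for $|m|\le K$.
\item Suppose $\|q\alpha\|_\T<M^{-17}$. Let $g_1$ consist of the modes $|m|\le M$ with $q\nmid m$, for which $\|m\alpha\|_\T\ge1/(2q)$. Let $h=h_s/2$. Then $|g-g_1|_{h_s}\le\gamma^2q^{-36}$. For $|m|\le K$, reducing $m$ modulo $q$ gives $\|g_0+m\alpha\|_\T\ge\gamma q^{-2}/4-2M^{-4}\ge\gamma q^{-2}/8$.
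\end{itemize}
In both cases $g_1=u(\cdot+\alpha)-u$, where $\langle u\rangle=0$ and $|u'|_{h_s}\le1/h$. The function $u$ is real for real arguments, and it changes by at most $1$ when $V$ moves by $r_{s+1}$. Hence $e(\pm u)$ is bounded on $|\Im\phi|\le2h$, and $|e(\pm u)|_h\le C/h$.

With $Z=e(u)Y_{ab}$, equation \eqref{eq:hom} becomes
$$
e(g_0+g-g_1)\,Z(\cdot+\alpha)-Z=e(u)(F_s)_{ab}.
$$
Project it onto the modes $|m|\le K$. In both cases $|g-g_1|_h$ is at most $16\gamma$ times the smallest divisor. So a Neumann series solves the projected equation with $Z$ of degree at most $K$, and $|Y_{ab}|_h\le M^{73}\varepsilon_s$. The discarded modes have order greater than $K$. They leave an error in \eqref{eq:hom} of at most $M^Ce^{-\pi M}$ in the norm $|\cdot|_{h/2}$.

Complete $Y$ by the symmetry of $F$, with zero diagonal, and conjugate by $e^Y$. The off-diagonal linear terms cancel. The new cocycle is $e(\xi^{s+1})e^{F_{s+1}}$, where
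$$
|F_{s+1}|_{h/2}\le CM^{146}\varepsilon_s^2+M^Ce^{-\pi M}\le\varepsilon_{s+1}.
$$
Since $h_{s+1}=M^{-18}\le h/2$, the induction closes.

On $\Pi_s$ the increment $\langle\xi^{s+1}-\xi^s\rangle$ is bounded by $\varepsilon_s$ and is $C\varepsilon_s/r_s$-Lipschitz. Extend it to $\Pi$ with the same bounds, and let $\tth-\theta$ be the sum of the extensions. Then $|\tth-\langle\xi^s\rangle|\le2\varepsilon_s$ on $\Pi_s$. By induction, \eqref{eq:NR} implies $V\in\Pi_s$ for all $s$. For such $V$ the conjugacies converge uniformly on $\T$.
\end{proof}

\subsection{The dual solution spaces}
Let $(Su)_m=u_{m+1}$ and $\widehat V=\sum_p\widehat V_pS^p$. The Aubry dual is
$$
(\wH_\phi u)_m=(\widehat Vu)_m+2\epsilon\cos\big(2\pi(\phi+m\alpha)\big)u_m,\qquad S\wH_\phi=\wH_{\phi+\alpha}S .
$$
The Bloch waves $\mathcal B(x,\psi)_m=e(mx)\sum_p\psi(p)e(p(\phi+m\alpha))$ satisfy $\wH_\phi\mathcal B(x,\psi)=\mathcal B(x,H_{V,x}\psi)$.

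Let $\ell_y$ be the space of sequences with $(e^{2\pi my}u_m)\in\ell^2$. For a hyperbolic height $y$, define
$$
\wG^y(m,m')=\int_{\Im x=y}e((m-m')x)\sum_pG_V(x)(p,0)\,e(p(\phi+m\alpha))\,dx .
$$
Moving the contour slightly up or down shows that $\wG^y$ is bounded on $\ell_y$. Fourier inversion gives $\wG^y\mathcal B(x,\psi)=\mathcal B(x,G_V(x)\psi)$ for $\Im x=y$. Each $\delta_m$ is an integral of such Bloch waves, so $\wG^y$ is the inverse of $\wH_\phi$ on $\ell_y$.

Let $y_1<y_2$ be hyperbolic heights in $[-r/2,r/2]$. Let $\mathbf 1_+$, $\mathbf 1_-$ and $\mathbf 1_0$ be the restrictions to $m\ge0$, $m<0$ and $m=0$. On $\ell_{y_1}+\ell_{y_2}$, the operator
$$
R_\phi=\wG^{y_1}\mathbf 1_++\wG^{y_2}\mathbf 1_-
$$
is a right inverse of $\wH_\phi$. Let $\cM(y_1,y_2)$ be the kernel of $\wH_\phi$ on this space. The next lemma is a version of the multiplicative Jensen formula \cite{GJYZ} and of the Hellmann--Feynman identity of \cite{LXZ,LWWZ}.

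\begin{lemma}\label{lem:dual}
One has $\dim\cM(y_1,y_2)=\omega(V;y_2)-\omega(V;y_1)$. Suppose that $U(\phi)$ is a continuous frame of this space, of class $C^1$ along a variation $\dot V=W$, and write $SU(\phi)=U(\phi+\alpha)C(\phi)$. Then
$$
\langle\tr C^{-1}\dot C\rangle=\cT_{y_2}(W)-\cT_{y_1}(W).
$$
\end{lemma}

\begin{proof}
Put $\Delta=\wG^{y_1}-\wG^{y_2}$. Averaging in $\phi$ gives
$$
\langle\Delta(m+p,m)\rangle=(\cT_{y_1}-\cT_{y_2})\big(e(p\,\cdot)\big).
$$
The projection onto the kernel is $I-R_\phi\wH_\phi=\Delta[\widehat V,\mathbf 1_+]$. It is of trace class and continuous in $\phi$. The $(m,m+p)$ entries of the commutator sum over $m$ to $p\widehat V_p$. Hence the mean trace is $(\cT_{y_1}-\cT_{y_2})(V')/2\pi i$, and \eqref{eq:slope} gives the dimension.

Differentiating $\wH U=0$ gives $\dot U=U\Xi-R_\phi\widehat WU$ for some matrix $\Xi(\phi)$. Moreover $S^{-1}R_{\phi+\alpha}S=R_\phi-\Delta\mathbf 1_0$. Insert both into the derivative of $SU(\phi)=U(\phi+\alpha)C(\phi)$. This gives
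$$
U\big(C^{-1}\dot C-\Xi+C^{-1}\Xi(\cdot+\alpha)C\big)=-\Delta\mathbf 1_0\widehat WU .
$$
On the kernel, $\Delta\mathbf 1_0\widehat W$ has rank at most one and trace $(\widehat W\Delta)(0,0)$. Take traces and average in $\phi$.
\end{proof}

\subsection{Acceleration and IDS at nonresonant parameters}

\begin{proposition}\label{prop:chart}
Fix $j\ge1$, $\mu>0$ and a bound for $\|V_1\|_r$, where $V_1\in\cV$. Let $\delta$ be sufficiently small, $0<\gamma\le\delta^2$ and $\delta\le y\le r/4$. For $V\in\BB(V_1,\delta)$ and $1\le a\le2j$, let $\theta_a(V)\in\C$ and $\psi_a(V)\in\C^{[-n,n]}$ be holomorphic, and real for real $V$. Assume the following on this ball.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|G_V(x)\|_{[\mu]}\le\delta^{-1}$ for $\Im x=\pm y$, and $\omega(V;\pm y)=\pm j$. For real $V$, $L(V)>0$.
\item $|\theta_a|\le2$, $|\Im\theta_a|\le y/2$, $\|\psi_a\|_{[\mu]}\le\delta^{-1}$, $\|H_{V,\theta_a}\psi_a\|_{[\mu]}\le\gamma^{600}$, and
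$$\textstyle\sum_mV'(\theta_a+m\alpha)\psi_a(m)^2=2\pi\sigma_a,\qquad\sigma_a=\pm1 .$$
\item $\|\theta_a-\theta_b+m\alpha\|_\T\ge\delta$ for $|m|\le2n$, unless $a=b$ and $m=0$.
\end{enumerate}
Then on $\Pi=\cV\cap\BB(V_1,\delta/2)$ there are real functions $\tth_a$, with $\tth_a-\theta_a$ bounded by $\gamma$ and $\gamma$-Lipschitz, and a constant $c_0$, such that every $V\in\Pi$ satisfying \eqref{eq:NR} has
$$
\omega(V)=j,\qquad N(V)=\widetilde N(V):=c_0+\sum_a\sigma_a\tth_a(V).
$$
\end{proposition}

We call these data a \emph{chart}, and we call $V$ \emph{nonresonant} if it satisfies \eqref{eq:NR}. The formula for $N$ is an instance of the relation between the IDS and the dual rotation number; compare \cite[\S4.3]{LWWZ}.

\begin{proof}
\textbf{Step 1. The slow cocycle.}
We work on $X=\ell_{-y}+\ell_y$, for $|\Im\phi|\le\mu/2\pi$. The bound on $G_V$ in (i) persists, up to a factor $2$, within $c\delta$ of the two lines. Hence $\|R_\phi\|\le C\delta^{-2}$. The form
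$$
\Omega_V(u,u')=i\sum_m\overline{u_m}\,\big([\widehat V,\mathbf 1_+]u'\big)_m
$$
is bounded on $X$ and Hermitian for real $V$. It satisfies
\begin{equation}\label{eq:green}
\Omega_V(Su,Su')-\Omega_V(u,u')=i\Big(\overline{u_0}\,(\wH u')_0-\overline{(\wH^*u)_0}\,u_0'\Big).
\end{equation}
In Gram matrices we evaluate the first argument at the conjugate parameters, so that they are holomorphic in $(\phi,V)$.

The waves $u_a=\mathcal B(\theta_a,\psi_a)$ satisfy
$$
Su_a(\phi)=e(\theta_a)u_a(\phi+\alpha),\qquad\|u_a\|_X\le C\delta^{-2},\qquad\|\wH u_a\|_X\le C\delta^{-1}\gamma^{600}.
$$
Their Gram entries $\Omega_{ab}(\phi)$ are trigonometric polynomials of degree at most $2n$. By \eqref{eq:green},
$$
e(\theta_b-\theta_a)\Omega_{ab}(\phi+\alpha)-\Omega_{ab}(\phi)=O(\delta^{-3}\gamma^{600}).
$$
By (iii), this controls all Fourier coefficients except the diagonal means. These are
$$
\langle\Omega_{aa}\rangle=i\sum_pp\widehat V_p\,e(p\theta_a)\sum_m\psi_a(m)^2e(pm\alpha)=\sigma_a .
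$$
Consequently, the exact solutions $(I-R_\phi\wH_\phi)u_a$ have Gram matrix $\mathsf G=J+O(\delta^{-10}\gamma^{600})$ for $|\Im\phi|\le\mu/4\pi$. By Lemma~\ref{lem:dual} they form a basis of $\cM(-y,y)$. As in \cite[\S4.1]{LWWZ}, multiply this basis by $(J\mathsf G)^{-1/2}$ to get a frame $U$ with Gram matrix $J$. Then $SU(\phi)=U(\phi+\alpha)C(\phi)$, where
$$
C=\diag(e(\theta_a))\,e^F,\qquad\|F\|\le\gamma^{502}.
$$
For real arguments, $C^*JC=J$ by \eqref{eq:green}. Lemma~\ref{lem:kam} now defines the $\tth_a$.

\step{Step 2. The acceleration.}
Let $V$ be nonresonant. Then $C$ is continuously conjugate to a unitary cocycle. So no nonzero $u\in\cM(-y,y)$ has $\|S^mu\|_X\to0$ as $m\to+\infty$. By convexity $\omega(V)\le j$. Suppose $\omega(V)<j$. Since $L(V)>0$, a small $y'>0$ is then a hyperbolic height with $\omega(V;y')<j$. By Lemma~\ref{lem:dual}, $\cM(y',y)\subset\cM(-y,y)$ contains some $u\ne0$. But $\|S^mu\|_X\le Ce^{-2\pi my'}$ for $m\ge0$, a contradiction.

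\step{Step 3. The IDS.}
Let $V\in\Pi$ and let $t>0$ be small. The height $0$ is hyperbolic for $V-it$. For this potential put $\cM^+=\cM(0,y)$ and $\cM^-=\cM(-y,0)$. Their dimensions add up to $2j$. Their elements solve $\wH u=itu$, where $\wH$ is the dual for $V$. Summing \eqref{eq:green} gives
$$
\Omega_V(u,u)=2t\sum_{m\ge0}|u_m|^2\ \text{ on }\cM^+,\qquad
\Omega_V(u,u)=-2t\sum_{m<0}|u_m|^2\ \text{ on }\cM^- .
$$
In the frame $U(\phi,V-it)$, the matrix of $\Omega_V$ tends to $J$ as $t\to0$. Hence $\cM^\pm$ is the graph of a map of norm at most $2$ over the coordinates with $\sigma_a=\pm1$. In these graph coordinates, $S$ acts on $\cM^\pm$ by a matrix $C^\pm$ close to $D^\pm=\diag(e(\theta_a))_{\sigma_a=\pm1}$. Using the principal logarithm, define
$$
\Theta^\pm(V-it)=\sum_{\sigma_a=\pm1}\theta_a+\frac1{2\pi i}\big\langle\log\det\big((D^\pm)^{-1}C^\pm\big)\big\rangle .
$$

Put $w(V-it)=\int\log(E-it)\,d\cN_V(E)$. Then $\partial_Ww=\cT_0(W)$, and $\Im w\to-\pi N(V)$ as $t\to0$. Lemma~\ref{lem:dual} gives
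$$
\partial_W\big(2\pi i(\Theta^+-\Theta^-)+2w\big)=\cT_y(W)+\cT_{-y}(W).
$$
For real $W$ the right side is real at $t=0$, so its imaginary part is $O(t)$. Integrate along a segment in $\Pi$. We find that $\Re(\Theta^+-\Theta^-)+\pi^{-1}\Im w$ takes the same value at the two endpoints, up to $O(t)$.

It remains to find the limit of $\Theta^\pm$ at a nonresonant $V$. Pass to the frame $UB$, with $B$ from Lemma~\ref{lem:kam}. The spaces $\cM^\pm$ remain graphs of bounded maps. The change of graph coordinates is close to the identity, so it adds a coboundary to $\log\det C^\pm$. In the new coordinates, $C^\pm=\diag(e(\xi_a))_{\sigma_a=\pm1}+O(t)$. Thus $\Theta^\pm(V-it)\to\sum_{\sigma_a=\pm1}\tth_a(V)$. Therefore $\sum_a\sigma_a\tth_a-N$ has the same value at all nonresonant points.
\end{proof}

\section{Typical potentials}

Fix $v_*\in\cV$ and $\varsigma>0$. Let $W_1,W_2,\dots$ be the positive multiples of $1,\cos2\pi x,\sin2\pi x,\cos4\pi x,\dots$ with $\|W_p\|_r=\varsigma2^{-p}$. We consider the random potential
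\begin{equation}\label{eq:probe}
v=v_*+\sum_{p\ge1}t_pW_p ,
\end{equation}
where the $t_p$ are independent and uniform in $[0,1)$. A \emph{cube} $Q$ of level $s$ is obtained by prescribing the first $s$ binary digits of $t_1,\dots,t_s$. A \emph{cell} of level $s$ is the product $I\times Q$ of such a cube with a half-open dyadic energy interval of length $\rho=2^{-s}$. Two cells are nested or disjoint. Over a cell, $v-E$ varies by $O(\rho)$. We write $3I$ for the concentric interval of length $3\rho$.

\subsection{Supercritical energies}
For $k\ge1$ let
$$
K_k(v)=\{E:\ L(v-E)>0,\ \omega(v-E)=k\}.
$$
Call a measurable set $Y\subset\T$ \emph{well sampled} if, for every progression $a+bj$ and every $\varepsilon>0$, there is an open set $O\supset Y$ such that $\{j\ge0:(a+bj)\alpha\in O\setminus Y\}$ has upper density less than $\varepsilon$. Finite unions of well sampled sets are well sampled. By Weyl's theorem, for such a set,
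\begin{equation}\label{eq:sampled}
\liminf_{M\to\infty}\frac1M\#\{0\le j<M:\ (a+bj)\alpha\in Y\}\ge\Leb Y .
\end{equation}

\begin{proposition}\label{prop:cell}
Let $v_0$ be of the form \eqref{eq:probe} and $E_0\in K_k(v_0)$. Then $(E_0,v_0)$ lies in cells $I\times Q$ of arbitrarily high level with the following property. For all $v\in Q$ outside a set of probability at most $\rho^2\PP(Q)$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for each $E_1\in K_k(v)\cap I$, the set $K_k(v)\cap(E_1-\rho,E_1+\rho)$ has positive Lebesgue measure and positive $d\cN_v$-measure;
\item if $k\ge2$, then for each such $E_1$ both $(E_1-\rho,E_1)$ and $(E_1,E_1+\rho)$ meet $K_k(v)\cup K_{k-1}(v)$;
\item if $k\ge2$, then $\cN_v(K_k(v)\cap I)$ is the union of a well sampled set and a set of measure at most $\rho^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:model} to $V_0=v_0-E_0$. We use parameters
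$$
\tau\gg\rho\gg\eta_1\gg\eta_2\gg\eta_3\gg\delta\gg\rho'\gg\gamma .
$$
Each is comparable to a large fixed power of the preceding one, and $\rho=2^{-s}$, $\rho'=2^{-s'}$. The exponents do not depend on $T$, so we may take $\tau^T\le\gamma^{700}$. Finally $\tau$ is taken small. In particular, $L>0$ at the real points of $\BB(V_0,\tau)$.

\step{Step 1. Exclusion of double collisions.}
By (P5), every unit vector of $\R^{2k}$ is the image under $d\Phi(V_0)$ of a combination of the $W_p$, $p\le3\log(1/\tau)\le s$, with coefficients at most $\tau^{-C}$. By the Cauchy--Binet formula, some $2k$ of these coordinates give a Jacobian matrix whose inverse has norm at most $\tau^{-C}$. On $\BB(V_0,C\rho)$, $d\Phi$ varies by at most $C\rho\tau^{-2}$. Hence
\begin{equation}\label{eq:expand}
|\Phi(V)-\Phi(\widetilde V)|\ge\rho\,|t-\widetilde t|
\end{equation}
whenever $V,\widetilde V$ are real, lie in this ball, and differ only in these $2k$ coordinates. For fixed $E$, the law of $\Phi(v-E)$ conditioned on $Q$ therefore has density at most $C\rho^{-4k}$.

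By a \emph{pair} we mean two roots of the same $P_i$. Suppose that two different pairs each have distance at most $\eta_1$. We can then move the roots by $O(\eta_1)$, preserving conjugation symmetry, so that the $P_i$ together have at most $2k-2$ distinct roots. Thus $\Phi$ lies within $C\eta_1$ of a fixed compact semialgebraic set of codimension two. This neighborhood has volume $O(\eta_1^2)$. The map $\Phi$ is $C\tau^{-1}$-Lipschitz, so we may restrict $E$ to a $\tau\eta_1$-net. The conditional probability that the event occurs for some $E\in I$ is at most
$$
C(\tau\eta_1)^{-1}\eta_1^2\rho^{-4k}\le\rho^3 .
$$
We exclude these $v$.

\step{Step 2. Charts.}
Call a point of $3I\times Q$ \emph{separated} if all pairs have distance at least $\eta_3$. Let $V_1=v-E$ be separated, with $2j$ real roots. Its other roots satisfy $|\Im\theta|\ge\eta_3/2$. By (P2) with $y=\eta_3/4$,
\begin{equation}\label{eq:j}
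\omega(V_1)\le\omega(V_1;y)=j .
\end{equation}
On $\BB(V_1,\delta)$ the roots are holomorphic and move by at most $\eta_3/100$. By (P3),
$$
\textstyle|\sum_mV'(\theta+m\alpha)\psi(m)^2|\ge\tau(\eta_3/2)^{2k}.
$$
So the vectors $\psi$ of the real roots can be normalized as in Proposition~\ref{prop:chart}(ii). If $j\ge1$, properties (P1)--(P3) then give all the hypotheses of that proposition. By (P3), moreover,
$$
\sigma_a\partial_E\theta_a=\frac{\sum_m\psi_a(m)^2}{|\sum_mV'(\theta_a+m\alpha)\psi_a(m)^2|}\ge c .
$$
Hence the difference quotients of $E\mapsto\widetilde N(v-E)$ lie in $[c,\delta^{-1}]$.

For each cell $I'\times Q'\subset3I\times Q$ of level $s'$ that contains a separated point with $j\ge1$, fix one such chart. It covers $3I'\times Q'$, and the number of real roots is constant on it. Complete $\tth=(\tth_a)$ to a vector of $\R^{2k}$ by the real and imaginary parts of the nonreal roots. The coefficients are Lipschitz functions of the roots, and $\tth-\theta$ is $C\gamma$-Lipschitz. So the completed vector satisfies \eqref{eq:expand} with $\rho'$ in place of $\rho$. Therefore
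\begin{equation}\label{eq:law}
\text{for $E\in3I'$, the law of $\tth(v-E)$ given $Q'$ has density at most $C\rho'^{-4k}$.}
\end{equation}
Thus each $E$ is resonant with conditional probability at most $C\gamma\rho'^{-4k}$. By Fubini's theorem and Markov's inequality, we may exclude a further set of conditional probability $\rho^3$ and assume that, in each chart with $v\in Q'$,
\begin{equation}\label{eq:few}
\Leb\{E\in3I':\ v-E\text{ is resonant}\}\le\gamma^{1/2}.
\end{equation}
The nonresonant energies belong to $K_j(v)$, and on them $\cN_v$ coincides with the bi-Lipschitz function $\widetilde N$. So on each side of a separated energy with $j\ge1$, within distance $\rho'$, the set $K_j(v)$ has positive Lebesgue measure and positive $d\cN_v$-measure.

\step{Step 3. Simple collisions.}
Let $E_1\in K_k(v)\cap I$. If $E_1$ is separated, then $j=k$ by \eqref{eq:j}, and (a), (b) follow from Step~2.

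Otherwise, by Step~1, exactly one pair $\theta_1,\theta_2$ has distance less than $\eta_3$, and all other pairs have distance greater than $\eta_1$. The close pair is invariant under conjugation, so it lies within $\eta_3$ of $\R$. Any other nonreal root would have $|\Im\theta|>\eta_1/2$. Since $\omega(v-E_1)=k$, property (P2) with $y=\eta_1/4$ rules this out.

For complex $E$ with $|E-E_1|\le\eta_1^{3k}$, the roots move by at most $\eta_1/10$. There the functions $\mathsf m=(\theta_1+\theta_2)/2$ and $\mathsf d=(\theta_1-\theta_2)^2$ are holomorphic. For real $E$ they are real, and so are the other $2k-2$ roots. Differentiate the factor $(x-\mathsf m)^2-\mathsf d/4$ of $P_i$ and use (P3) with $W=-1$. At $E_1$ we get
$$
\tau/2\le|\partial_EP_i(\theta_1)|\le C\big(\eta_3\eta_1^{-3k}+|\mathsf d'(E_1)|\big).
$$
Hence $|\mathsf d'|\ge\tau^2$ for $|E-E_1|\le\eta_2$. So $E_1-\eta_2$ and $E_1+\eta_2$ are separated, and $\mathsf d$ has opposite signs at these two energies. One of them has $j=k$ and the other has $j=k-1$. Step~2 again gives (a) and (b).

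The bound on $\mathsf d'$ also shows that a nonseparated energy within $\eta_2$ of $E_1$ lies within $\eta_3$ of $E_1$. So the nonseparated part of $K_k(v)\cap I$ is covered by $\eta_2^{-1}$ intervals of radius $\eta_3$. By (P4), its $d\cN_v$-measure is at most $\eta_2^{-1}\tau^{-1}\eta_3^{1/(2k+1)}\le\rho^3$.

\step{Step 4. Counting the labels.}
Let $k\ge2$. The separated part of $K_k(v)\cap I$ is covered by the charts with $j=k$, $I'\subset I$ and $v\in Q'$. In such a chart let $\mathcal R$ be the set of nonresonant energies in the interior of $I'$. By \eqref{eq:few}, $I'$ lies between two nonresonant energies within $2\gamma^{1/2}$ of its endpoints. Since $\cN_v$ is monotone,
$$
d\cN_v(I'\setminus\mathcal R)\le C\delta^{-1}\gamma^{1/2}.
$$
The sum over all $I'$ is at most $\rho^3$. To prove (c), it now suffices to show that $\cN_v(\mathcal R)$ is well sampled for almost every $v\in Q'$.

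For $m\in\Z$, take the energies $E\in\overline{I'}$ at which \eqref{eq:NR} fails for this $m$. Let $U_m(v)$ be their image under $E\mapsto\widetilde N(v-E)$. This set is compact, and $\cN_v(\mathcal R)$ is an open interval with $\bigcup_mU_m$ removed. Put $w=(2+|m|)^{-2}$. Below, $C'$ may depend on the chart, but not on $m$ or $\vartheta$.

Suppose $\dist(\vartheta,U_m)\le2w$. Then for some $a\ne b$ the inequalities
$$
\Big\|c_0+\sum_p\sigma_p\tth_p-\vartheta\Big\|_\T\le C'w,\qquad\|\tth_a-\tth_b+m\alpha\|_\T\le C'w
$$
hold for all $E$ in a subinterval of $3I'$ of length $\rho'w$. The two linear forms in $\tth$ are independent, because $2k\ge4$. By \eqref{eq:law}, for each fixed $E$ these inequalities have probability at most $C'w^2$. Integration in $E$ gives
$$
\PP\{\dist(\vartheta,U_m)\le2w\mid Q'\}\le C'w\qquad\text{for every }\vartheta\in\T .
$$
Apply Lemma~\ref{lem:max} to each of the countably many progressions. Since $\sum_mw\log(1/w)<\infty$, almost surely $\sum_m\sup_M\mathsf A_M(U_m)<\infty$ for all of them. Let $O$ be the same open interval with only the $U_m$, $|m|\le m_0$, removed. Then $O$ is open, and $O\setminus\cN_v(\mathcal R)\subset\bigcup_{|m|>m_0}U_m$. The upper density of visits to this union tends to zero as $m_0\to\infty$. So $\cN_v(\mathcal R)$ is well sampled.
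\end{proof}

\begin{proposition}\label{prop:as}
Almost every $v$ in \eqref{eq:probe} has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If an open interval meets $K_k(v)$, the intersection has positive Lebesgue measure and positive $d\cN_v$-measure.
\item For $k\ge2$, each point of $K_k(v)$ is a limit of points of $K_k(v)\cup K_{k-1}(v)$ from both sides.
\item The set $Y=\cN_v\big(\bigcup_{k\ge2}K_k(v)\big)$ satisfies \eqref{eq:sampled} for every progression.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $k$. Among the cells of level at least $s_0$ given by Proposition~\ref{prop:cell}, let $\mathcal F(s_0)$ be the family of maximal ones. They are disjoint and cover $\{(E,v):E\in K_k(v)\}$. Their energies lie in a bounded interval, so
$$
\sum_{I\times Q\in\mathcal F(s_0)}|I|^2\,\PP(Q)\le2^{-s_0}\sum_{I\times Q\in\mathcal F(s_0)}|I|\,\PP(Q)\le C2^{-s_0}.
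$$
This is summable in $s_0$. Hence, almost surely, $v$ avoids the exceptional sets of all cells of $\mathcal F(s_0)$ for large $s_0$. Also almost surely, the sum of $|I|^2$ over the cells of $\mathcal F(s_0)$ with $v\in Q$ tends to zero. The first fact gives (a) and (b). Together, the two facts show that $Y$ contains well sampled sets of measure arbitrarily close to $\Leb Y$. This gives (c).
\end{proof}

\subsection{Subcritical energies}
Generic openness of subcritical gaps goes back to Moser--P\"oschel \cite{MP} and Puig \cite{Puig}, and the averaging step at Liouville frequencies is from \cite{AYZ}. We need the following measure-theoretic version.

\begin{lemma}\label{lem:sub}
For almost every $v$ in \eqref{eq:probe}, no label is collapsed at a subcritical energy.
\end{lemma}

\begin{proof}
Fix $\ell$, and suppose it is collapsed for $v_0$ at a subcritical energy $E_0$. We show that, in cubes $Q\ni v_0$ of arbitrarily high level $s$, the label is open with conditional probability $1-o(1)$. By martingale convergence, such $v_0$ form a null set.

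Apply Theorem~\ref{thm:known}(c). If $\beta(\alpha)=0$, let $s$ be any large integer; otherwise let $s=\lfloor4^{-n}q_{n+1}\rfloor$. With $\rho=2^{-s}$ and a fixed $h\le r$, the conjugacy \eqref{eq:AR} satisfies
$$
|d|\le C,\qquad\|B\|_h\le\rho^{-o(1)},\qquad\|F\|_h\le\rho^{10}.
$$
Moreover $\|m\alpha\|_\T\ge\rho^{o(1)}$ for $0<|m|\le Cs$. Let $\mathbf b^{\mathsf T}$ be the first row of $B$, and let $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put $w=(E-E_0)-(v-v_0)$. Passing from $(E_0,v_0)$ to $(E,v)$ multiplies \eqref{eq:AR} on the right by $I+w\mathsf J\mathbf b\mathbf b^{\mathsf T}$. For $\|w\|_r=O(\rho)$, solve the linearized conjugacy equation for the modes $0<|m|\le Cs$. A conjugacy close to the identity then brings the cocycle to
$$
\pm\mathsf C+O\big(\rho^{-o(1)}(\|w\|_r^2+\rho^{10})\big),\qquad
\mathsf C=(I+d\mathfrak L)\exp\big(\mathsf J\langle w\mathbf b\mathbf b^{\mathsf T}\rangle\big).
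$$
Suppose that $\tr\mathsf C>2$ and that the error is smaller than $c(\tr\mathsf C-2)/\|\mathsf C-I\|$. In an eigenbasis of $\mathsf C$, the cocycle then strictly preserves a constant cone. So $E$ lies in a gap of $v$, and by the condition on $\deg B$ its label is $\ell$.

The second row of $A_1$ is $(1,0)$. Hence $\mathbf b(x)^{\mathsf T}$ is the second row of $\pm B(x+\alpha)(I+d\mathfrak L+F)$. Since $\|B\xi\|\ge\rho^{o(1)}$ for unit vectors $\xi$, this gives $\langle\mathbf b_1^2\rangle\ge\rho^{o(1)}$. If $|d|\le\rho^2$, it gives the matrix bound $M_0:=\langle\mathbf b\mathbf b^{\mathsf T}\rangle\ge\rho^{o(1)}$.

If $|d|>\rho^2$, take $v=v_0$ and $w=-\rho^3\operatorname{sgn}d$. Then $\tr\mathsf C-2\ge|d|\rho^{3+o(1)}$ and $\|\mathsf C-I\|\le2|d|$. So $\ell$ would be open for $v_0$. Thus $|d|\le\rho^2$, and we absorb $d$ into the error.

Write $M_0^{-1/2}\mathbf b=(z_1,z_2)^{\mathsf T}$ and $z=z_1+iz_2$, so that $\langle|z|^2\rangle=2$ and $\langle z^2\rangle=0$. For $v\in Q$ choose $E$ with $\langle w|z|^2\rangle=0$. Then $\|w\|_r=O(\rho)$. The symmetric matrix $M_0^{-1/2}\langle w\mathbf b\mathbf b^{\mathsf T}\rangle M_0^{-1/2}$ has eigenvalues $\pm\frac12|\langle(v-v_0)z^2\rangle|$. By the cone criterion, $\ell$ is open as soon as
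$$
|\langle(v-v_0)z^2\rangle|\ge\rho^{3/2}.
$$
The function $z^2$ has $L^1$-norm $2$, and $\|z^2\|_h\le\rho^{-o(1)}$. Hence $|\langle W_pz^2\rangle|\ge\rho^{o(1)}$ for some $p=o(s)$. As $t_p$ ranges over an interval of length $\rho$, the displayed inequality fails with probability at most $\rho^{1/2-o(1)}$.
\end{proof}

\subsection{Proofs of the main results}
Let $\mathcal G$ be the set of potentials that satisfy the conclusions of Theorems~\ref{thm:density} and~\ref{thm:strata}. It is Borel, since $\cN_v(E)$ is continuous and $\omega_v(E)$ is upper semicontinuous in $(E,v)$. We show that $\mathcal G$ contains every $v\in\mathcal A$ with the properties in Proposition~\ref{prop:as} and Lemma~\ref{lem:sub}. It follows that
\begin{equation}\label{eq:null}
\PP\{v\in\mathcal A\setminus\mathcal G\}=0\qquad\text{for every $v_*$ and every $\varsigma$.}
\end{equation}
Thus the complement of $\mathcal A\setminus\mathcal G$ is prevalent. By Theorem~\ref{thm:known}(a), so is $\mathcal G$. Fix such a $v$, and note that $K_k(v)=\{\omega_v=k\}$ for $k\ge1$.

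\subsection*{Proof of Theorem~\ref{thm:strata}}
The assertion on measures is Proposition~\ref{prop:as}(a). Suppose $\omega_v(E')>j>\omega_v(E'')$ with $E',E''\in I$, and, say, $E'<E''$. By upper semicontinuity there is a largest $E_1\in[E',E'']$ with $\omega_v(E_1)>j$. Then $E_1<E''$ and $\omega_v(E_1)\ge2$. By Proposition~\ref{prop:as}(b), some $E\in(E_1,E'')$ has $\omega_v(E)\ge\omega_v(E_1)-1\ge j$. The choice of $E_1$ forces $\omega_v(E)=j$.\qed

\subsection*{Proof of Theorem~\ref{thm:density}}
Let $Y=\cN_v(\{\omega_v\ge2\})$. This set is compact, and $\Leb Y=\mathfrak d(v)$.

By Proposition~\ref{prop:as}(b), an energy of acceleration at least two is a limit of spectral energies from both sides. So the level set of $\cN_v$ through it is a single point. Conversely, the energy of a collapsed label belongs to the spectrum. It is not critical, since $v\in\mathcal A$. It is not subcritical, by Lemma~\ref{lem:sub}. It does not have acceleration one, by Theorem~\ref{thm:known}(b). Therefore
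$$
\mathcal C(v)=\{\ell\ne0:\ \{\ell\alpha\}\in Y\}.
$$
In each progression, this set has upper density at most $\Leb Y$, by Weyl's theorem and the compactness of $Y$. Its lower density is at least $\Leb Y$, by Proposition~\ref{prop:as}(c). This proves \eqref{eq:density}. If $\omega_v\le1$ everywhere, then $Y$ is empty and all labels are open. Otherwise $\mathfrak d(v)>0$ by Proposition~\ref{prop:as}(a).\qed

\subsection*{Proof of Theorem~\ref{thm:goldstein}}
We divide the operator by $\lambda$. The hopping strength becomes $\epsilon=1/\lambda$, and the potential at energy $\lambda E$ becomes $V=f-E$.

Let $f-E_0$ have $2j$ zeros on $\T$, counted with multiplicity. Choose a small $y>0$ so that it has no other zeros in $|\Im x|\le y$. For $V$ near $f-E_0$ and small $\epsilon$, a Neumann series shows that $\pm y$ are hyperbolic heights, with $G_V(x)(0,0)=V(x)^{-1}+O(\epsilon)$. By \eqref{eq:slope} and the argument principle, $\omega(V;\pm y)=\pm j$. For real $V$, convexity gives
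\begin{equation}\label{eq:large}
\omega(V)\le j,\qquad L(V)\ge\log\lambda-C .
\end{equation}
By compactness of $f(\T)$, the whole spectrum is supercritical for large $\lambda$, as in \cite{SS}. If $f$ is Morse with two critical points, then $j\le1$ for all $E_0$. In that case Theorem~\ref{thm:known}(b) gives $\mathcal C(\lambda f)=\varnothing$.

Now let $f$ have fundamental period one. Let $E_0\in f(\T)$ be a regular value, and let $\theta_1(V),\dots,\theta_{2j}(V)$ be the zeros of $V$ near $\T$. Suppose that the numbers $f'(\theta_a)$ are distinct at $E_0$. This excludes only countably many values. Indeed, otherwise some $\theta_a-\theta_b$ would be constant in $E$ on an interval, and $f$ would have a smaller period.

Apply Proposition~\ref{prop:chart} at $V_1=f-E_0$, with $n=0$, $\mu=1$, a fixed small $\delta$, and
$$
\psi_a=\big(2\pi\sigma_a/V'(\theta_a)\big)^{1/2}\delta_0,\qquad\sigma_a=\operatorname{sgn}f'(\theta_a),\qquad\gamma=\epsilon^{1/700}.
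$$
Let $I$ be an interval in a small neighborhood of $E_0$, independent of $\lambda$. On $I$, the difference quotients of each $\tth_a-\tth_b$ are bounded away from zero. So the resonant energies have measure $O(\gamma)$. At the other energies $\omega=j$ and $N=\widetilde N$, where $\partial_E\widetilde N=\sum_a|f'(\theta_a)|^{-1}+O(\gamma)$. Hence
$$
d\cN_{\lambda f}\big(\lambda I\cap\{\omega_{\lambda f}=j\}\big)\ge\Leb f^{-1}(I)-O(\gamma).
$$
Exhaust the allowed values $E_0$ by finite disjoint unions of such intervals. We obtain
$$
\liminf_{\lambda\to\infty}d\cN_{\lambda f}(\{\omega_{\lambda f}=j\})\ge\Leb\{x:\ \#f^{-1}(f(x))=2j\},\qquad j\ge1 .
$$
The right sides add up to one, and $d\cN_{\lambda f}$ is a probability measure. This proves \eqref{eq:limit}.

Finally, let $f$ be random as in \eqref{eq:probe}. For each $\lambda>0$, the potential $\lambda f$ is again of that form. By \eqref{eq:null} and Fubini's theorem, almost every $f$ satisfies $\lambda f\notin\mathcal A\setminus\mathcal G$ for almost every $\lambda$. Almost every $f$ also has fundamental period one, and then $\lambda f\in\mathcal A$ for large $\lambda$ by \eqref{eq:large}. Since $v_*$ is arbitrary, a prevalent $f$ has $\lambda f\in\mathcal G$ for almost every large $\lambda$.\qed

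\begin{thebibliography}{99}

\bibitem{Avila15} A.~Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

\bibitem{AFK} A.~Avila, B.~Fayad and R.~Krikorian, \emph{A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. \textbf{21} (2011), 1001--1019.

\bibitem{AYZ} A.~Avila, J.~You and Q.~Zhou, \emph{Dry Ten Martini Problem in the non-critical case}, arXiv:2306.16254.

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{FSW} J.~Fr\"ohlich, T.~Spencer and P.~Wittwer, \emph{Localization for a class of one-dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{132} (1990), 5--25.

\bibitem{Furman} A.~Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

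\bibitem{Ge} L.~Ge, \emph{The Dry Ten Martini Problem for subcritical Type I operators}, arXiv:2609.37438.

\bibitem{GJ} L.~Ge and S.~Jitomirskaya, \emph{Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators}, preprint.

\bibitem{GJY} L.~Ge, S.~Jitomirskaya and J.~You, \emph{The Robust Ten Martini Problem}, arXiv:2609.15812.

\bibitem{GJY+} L.~Ge, S.~Jitomirskaya and J.~You, \emph{The Supercritical Ten Martini Problem}, arXiv:2611.13068.

\bibitem{GJYZ} L.~Ge, S.~Jitomirskaya, J.~You and Q.~Zhou, \emph{Multiplicative Jensen's formula and quantitative global theory of one-frequency Schr\"odinger operators}, arXiv:2306.16387.

\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. \textbf{18} (2008), 755--869.

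\bibitem{HS} R.~Han and W.~Schlag, \emph{Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles}, arXiv:2212.05988.

\bibitem{HSY} R.~Han, W.~Schlag and F.~Yang, \emph{Cantor spectrum at a fixed Diophantine frequency}, arXiv:2611.31904.

\bibitem{HY} X.~Hou and J.~You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. \textbf{190} (2012), 209--260.

\bibitem{HSY92} B.~Hunt, T.~Sauer and J.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{JM82} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{LWWZ} X.~Li, D.~Wang, Z.~Wang and Q.~Zhou, \emph{Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators}, arXiv:2611.35528.

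\bibitem{CCB} X.~Li, Z.~Wang, J.~You and Q.~Zhou, \emph{Transfer operators, canonical center dynamics, and spectral applications for long-range operators}, arXiv:2606.29154.

\bibitem{LXZ} X.~Li, D.~Xu and Q.~Zhou, \emph{Monotonicity, global symplectification and the stability of Dry Ten Martini Problem}, arXiv:2601.02222.

\bibitem{LWX} J.~Liang, Y.~Wang and J.~Xu, \emph{Positive-measure acceleration strata for prevalent perturbations of $N$-fold pullbacks of supercritical almost Mathieu potentials}, arXiv:2610.05243.

\bibitem{MP} J.~Moser and J.~P\"oschel, \emph{An extension of a result by Dinaburg and Sinai on quasi-periodic potentials}, Comment. Math. Helv. \textbf{59} (1984), 39--85.

\bibitem{Puig} J.~Puig, \emph{A nonperturbative Eliasson's reducibility theorem}, Nonlinearity \textbf{19} (2006), 355--376.

\bibitem{SS} E.~Sorets and T.~Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. \textbf{142} (1991), 543--566.

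\end{thebibliography}

\end{document}
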